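\documentclass[a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1 (#2).}}

\begin{document}
\title{The sharp threshold for the mean-field limit of Coulomb and Riesz
gradient flows with ill-prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ particles on the $d$-dimensional torus that follow the gradient
flow of the Riesz energy with kernel $|x|^{-s}$, $1\le s<d$. Existing proofs
of the mean-field limit require the initial energy to converge or the
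particles to be well separated. We show that the limit holds without either
assumption as soon as the initial $W_\infty$-distance to the limit density is
$o(r_N)$, where $r_N=N^{-(s-1)/(s(d-1))}$ for $s>1$ and
$r_N=(\log N)^{-1/(d-1)}$ for $s=1$. It can fail when this distance is of
order $r_N$. In the plane, and for the Coulomb interaction in three
dimensions, $W_\infty$ may be replaced by $W_2$. The proofs use convex test
functions to show that the flow removes its excess energy before any mass has
moved a macroscopic distance.
\end{abstract}

\section{Introduction}

\subsection{Mean-field limits of singular gradient flows}

For particles that interact through a Lipschitz force, Dobrushin's
estimate~\cite{Dobrushin} shows that weak convergence of the initial
empirical measures is enough for the mean-field limit. For singular forces
the available theorems ask for more. The $W_\infty$-method of
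Hauray~\cite{Hauray} and Carrillo, Choi and Hauray~\cite{CCH} applies below
the Coulomb singularity, and needs a lower bound on the smallest distance
between particles. The modulated-energy method of Duerinckx~\cite{Duerinckx}
and Serfaty~\cite{Serfaty} now covers all Riesz
interactions~\cite{NRS,CRS,HRS}; see~\cite{Rosenzweig} for a survey. It needs
\emph{well-prepared} data, whose energy converges to that of the limit. The
recent multiscale method of Nguyen and Serfaty~\cite{NS} allows far more
general forces. For the Coulomb force in dimension $d\ge3$ it assumes that
the particles are separated by $cN^{-1/d}$, and it gives convergence for a
short time.

These hypotheses concern the microscopic arrangement of the particles. They
can be destroyed by moving a single particle a distance of order $N^{-1/d}$.
On the line they can be avoided, because the energy is convex there~\cite{BO}.
In higher dimensions it has, to our knowledge, remained open whether they
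are needed for repulsive gradient flows, and what should take their place.

\medskip
In this paper we answer this question for all Riesz exponents $1\le s<d$.
There is an explicit length $r_N$, much larger than the typical distance
between particles. The arrangement of the particles on scales $o(r_N)$ has no
effect on the limit, while their arrangement on the scale $r_N$ can change it.

\subsection{The particle system}

Let $d\ge2$, $1\le s<d$ and $\T^d=\R^d/\Z^d$. We write $|x|$ for the distance
from $x\in\T^d$ to the origin. With $p_\tau$ the heat kernel of $\T^d$ and
$\alpha=(d-s)/2$, the periodic Riesz potential is
\begin{equation}\label{def:g}
g=c_{d,s}\int_0^\infty \tau^{\alpha-1}(p_\tau-1)\,d\tau .
\end{equation}
The constant is chosen so that $g(x)-|x|^{-s}/s$ is smooth near the origin.
The Coulomb case is $s=d-2$. The force $K=-\nabla g$ is odd and satisfies
\begin{equation}\label{eq:K}
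|K(x)|\le C|x|^{-s-1},\qquad
K(x)=\frac{x}{|x|^{s+2}}+O(|x|)\quad\text{for }|x|\le\tfrac14 .
\end{equation}
We consider the system
\begin{equation}\label{ode}
\dot x_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad
\mu_N(t):=\frac1N\sum_{i=1}^N\delta_{x_i(t)},
\end{equation}
with $N\ge2$ distinct initial positions. Its expected limit is
\begin{equation}\label{pde}
\partial_t\rho+\dv(\rho\,K*\rho)=0,\qquad \rho(0)=\rho_0 .
\end{equation}
We take a smooth solution of~\eqref{pde} as given; see~\cite{CJ,CRS} for
existence results.

\subsection{Energy and preparation}

The energy
\[
H(\mu):=\iint_{x\ne y}g(x-y)\,d\mu(x)\,d\mu(y)
\]
does not increase along~\eqref{ode}, since
$\frac{d}{dt}H(\mu_N)=-\frac2N\sum_i|\dot x_i|^2$. The particles therefore
never collide, and \eqref{ode} has a unique global solution.

Initial data with $\mu_N(0)\rightharpoonup\rho_0$ are well prepared if
$H(\mu_N(0))\to H(\rho_0)$. In what follows, $H(\mu_N(0))$ is allowed to
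diverge at any rate. The excess energy is then released almost at once, and
the question is whether this release displaces a positive fraction of the mass.

\subsection{Main results and outline}

Define
\[
r_N:=\begin{cases}(\log N)^{-\frac1{d-1}}&\text{if }s=1,\\[1mm]
N^{-\frac{s-1}{s(d-1)}}&\text{if }1<s<d.\end{cases}
\]
Let $W_2$ and $W_\infty$ denote the Wasserstein distances on $\T^d$.

\begin{Theorem}\label{th:main}
Let $\rho$ be a smooth solution of~\eqref{pde} on $[0,T]\times\T^d$, with
$\rho_0$ a probability density. Assume one of the following conditions.
\begin{enumerate}
\item[(a)] $\mu_N(0)\rightharpoonup\rho_0$, and there are $\Lambda<\infty$
and radii $0<R_N=o(r_N)$ such that
\[
\mu_N(0)\bigl(B(z,R_N)\bigr)\le\Lambda R_N^d\qquad\text{for all }z\in\T^d .
\]
This holds in particular if $W_\infty(\mu_N(0),\rho_0)=o(r_N)$.
\item[(b)] $s(d-1)\le2$ and $W_2(\mu_N(0),\rho_0)=o(r_N)$.
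\end{enumerate}
Then
\begin{equation}\label{conclusion}
\sup_{0\le t\le T}W_2(\mu_N(t),\rho(t))\to0,\qquad
H(\mu_N(t))\to H(\rho(t))\quad\text{for every }t\in(0,T].
\end{equation}
\end{Theorem}

Condition (b) covers all our exponents in the plane. It also covers the
Coulomb interaction in three dimensions, where it reads
\[
W_2^2(\mu_N(0),\rho_0)\,\log N\to0 .
\]
In neither (a) nor (b) can $o(r_N)$ be weakened to $O(r_N)$.

\begin{Theorem}\label{th:sharp}
There is a smooth positive probability density $\rho_0$ with the following
property. Let $m,n\to\infty$ be sequences of integers, put $N=m^{d-1}n$, and
suppose that $1/m\ge c\,r_N$ for some $c>0$. Then there are initial
configurations with
\[
W_\infty(\mu_N(0),\rho_0)\le C/m
\]
such that, whatever $T>0$, no subsequence of $\mu_N(t)$ converges for all
$t\in[0,T]$ to a continuous weak solution of~\eqref{pde}.
\end{Theorem}

One obtains $1/m\asymp r_N$ by taking $n=\lceil m^{(d-1)/(s-1)}\rceil$ if
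$s>1$, and $n=\lceil \exp(m^{d-1})\rceil$ if $s=1$.

Section~\ref{sec:prelim} reduces Theorem~\ref{th:main} to a statement about a
short initial layer. We prove that statement under condition (b) in
Section~\ref{sec:transport} and under condition (a) in
Section~\ref{sec:local}. Section~\ref{sec:sharp} contains the proof of
Theorem~\ref{th:sharp}. Appendix~\ref{app:heur} explains the value of $r_N$
heuristically, and Appendix~\ref{app:mod} gives the modulated-energy argument
that we use after the initial layer.

\subsection{Discussion}

Since $s<d$, we have $r_N\gg N^{-1/d}$. A cube of side $r_N$ typically
contains $N^{(d-s)/(s(d-1))}$ particles, up to a logarithm when $s=1$.
Theorem~\ref{th:main} allows arbitrary rearrangements inside cubes that are
only slightly smaller than this.

\textbf{What is new.} The new ingredients are the initial-layer estimates,
Theorems~\ref{th:transport} and~\ref{th:local}, and the matching example.
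Appendix~\ref{app:mod} is a version of the known argument
of~\cite{Duerinckx,Serfaty}. It uses a splitting of the kernel into positive
parts, in the spirit of~\cite{BJW,HRS}, and is included for completeness.

\textbf{Convex test functions.} In the weak form of~\eqref{ode}, a convex
test function gives every close pair of particles a contribution of the same
sign. In Section~\ref{sec:transport} this function is a Kantorovich
potential. Deriving Wasserstein estimates from such potentials, with only the
sign of their second derivatives under control, is a known
technique~\cite{AGS,PP}. In Section~\ref{sec:local} the function is the
convolution of $|x|$ with a localized empirical measure. This is the weight
of the interaction Morawetz estimate~\cite{CKSTT}; see~\cite{Moini,JW} for
kinetic versions. Our bound on the resulting three-point term resembles the
comparison with Wolff potentials in~\cite{MPV}.

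\textbf{Limitations.} We work on the torus, without noise, and with a smooth
limit. The proof relies on the force being repulsive and radial near the
origin, so it says nothing about conservative flows. We do not determine the
threshold in terms of $W_2$ when $s(d-1)>2$.

\section{Weak formulation and short-range energy}\label{sec:prelim}

Constants $c,C$ depend on $d$ and $s$, and on other quantities where stated.
It is convenient to put
\[
\Theta_N(R):=\Bigl(\frac R{r_N}\Bigr)^{s(d-1)}
=\begin{cases}R^{d-1}\log N&\text{if }s=1,\\
N^{s-1}R^{s(d-1)}&\text{if }s>1.\end{cases}
\]

\subsection{The weak formulation}

Because $K$ is odd, $\mu=\mu_N$ satisfies, for every $\phi\in C^2(\T^d)$,
\begin{equation}\label{weak}
\frac d{dt}\int\phi\,d\mu=\frac12\iint_{x\ne y}
\bigl(\nabla\phi(x)-\nabla\phi(y)\bigr)\cdot K(x-y)\,d\mu(x)\,d\mu(y).
\end{equation}
A \emph{continuous weak solution} of~\eqref{pde} is a function
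$\rho\in C([0,T]\times\T^d)$ with $\rho(0)=\rho_0$ that
satisfies~\eqref{weak} after integration in time.

\subsection{Short-range energy}

For $0<\delta\le1/4$ we set
\[
I_\delta(\mu):=\iint_{0<|x-y|<\delta}|x-y|^{-s}\,d\mu(x)\,d\mu(y).
\]

\begin{Definition}
A sequence of solutions of~\eqref{ode} \emph{becomes prepared at $\rho_0$} if
for every $\theta>0$ there are $\delta\in(0,1/4]$ and times $t_N\to0$ such that
\[
\sup_{0\le t\le t_N}W_2(\mu_N(t),\rho_0)\to0
\qquad\text{and}\qquad
\limsup_{N\to\infty}I_\delta(\mu_N(t_N))\le\theta .
\]
\end{Definition}

\begin{Proposition}\label{prop:mod}
Let $\rho$ be as in Theorem~\ref{th:main}. If $(\mu_N)$ becomes prepared at
$\rho_0$, then \eqref{conclusion} holds.
\end{Proposition}

This is proved in Appendix~\ref{app:mod}. It remains to show that each of (a)
and (b) makes the sequence become prepared.

\section{Preparation by optimal transport}\label{sec:transport}

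In this section constants may also depend on $\|\rho_0\|_\infty$.

\begin{Theorem}\label{th:transport}
Let $s(d-1)\le2$, let $\rho_0$ be a bounded probability density, and put
$D(t):=W_2^2(\mu_N(t),\rho_0)$. For every $\delta\in(0,1/4]$ and almost
every $t$,
\begin{equation}\label{ineq:D}
\dot D+I_\delta(\mu_N)\le C_1\delta^{d-s}+C\,\Theta_N(\sqrt D)
+C\delta^{-s-1}\sqrt D .
\end{equation}
\end{Theorem}

The proof uses the following property of convex functions.

\begin{Lemma}\label{lem:convex}
Let $\psi:\R^d\to[0,\infty)$ be convex and let $r,\tau>0$. The set of
$b\in B(0,r)$ with $\psi(b)\le2\tau^2$ and $|\nabla\psi(b)|\ge\tau/2$ has
Lebesgue measure at most $Cr^{d-1}\tau$.
\end{Lemma}

\begin{proof}
Every line meets $\{\psi\le2\tau^2\}$ in an interval, and on this interval
$\psi$ has total variation at most $4\tau^2$. Integrating over lines parallel
to the axes gives
\[
\int_{B(0,r)\cap\{\psi\le2\tau^2\}}|\nabla\psi|\le Cr^{d-1}\tau^2 .
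\]
The claim follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:transport}]
The function $D$ is locally Lipschitz. Fix a time at which it is
differentiable, and regard $\rho_0$ as a periodic function on $\R^d$. By the
periodic version of Brenier's theorem~\cite{Cordero}, there is a convex
$\Psi:\R^d\to\R$ such that $\xi(y):=\nabla\Psi(y)-y$ is periodic,
$|\xi|\le\sqrt d/2$, and $\nabla\Psi$ induces the optimal map from $\rho_0$
to $\mu_N$. Each lift $x\in\R^d$ of a particle has a \emph{cell}
$V=\{\nabla\Psi=x\}$ of $\rho_0$-mass $1/N$. Choose one lift of each particle,
with cells $V_1,\dots,V_N$, and write
\[
\ell_V^2:=N\int_V|\xi|^2\rho_0,\qquad\text{so that}\qquad
D=\frac1N\sum_i\ell_{V_i}^2 .
\]

\step1{Differentiation}
Keeping the cells fixed while the particles move gives an admissible
transport. Hence $\dot D\le2\sum_i\int_{V_i}\xi\cdot\dot x_i\,\rho_0$. We
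insert~\eqref{ode} and symmetrize. By~\eqref{eq:K}, the kernel $K$ differs
from $x|x|^{-s-2}\mathbf 1_{|x|<\delta}$ by at most $C\delta^{-s-1}$, and this
difference contributes at most $C\delta^{-s-1}\sqrt D$. For
$y\in\bigcup_iV_i$ and $y'\in\R^d$ put
\[
a:=\nabla\Psi(y')-\nabla\Psi(y),\qquad b:=y'-y .
\]
Then $\xi(y')-\xi(y)=a-b$, and $a\cdot b\ge0$ by convexity. Adding
$I_\delta(\mu_N)$ to both sides, we obtain
\begin{equation}\label{eq:ab}
\dot D+I_\delta(\mu_N)\le
\iint_{0<|a|<\delta}\frac{2|a|^2-a\cdot b}{|a|^{s+2}}\,
\rho_0(y)\rho_0(y')\,dy\,dy'+C\delta^{-s-1}\sqrt D .
\end{equation}

\step2{Very close particles}
Let $V$ be the cell of $x$. At least three quarters of its mass lie in
$B(x,2\ell_V)$. Put $\tau_V:=c/(N\ell_V^{d-1})$, with $c$ so small that any
slab of thickness $4\tau_V$ meets this ball in a set of mass at most $1/(4N)$.

Let $V'$ be another cell. On $V\times V'$ the vector $a$ is constant. Since
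$a\cdot b\ge0$, a hyperplane orthogonal to $a$ separates $V$ from $V'$. At
least half of the mass of $V$ lies at distance at least $4\tau_V$ from this
hyperplane. The $\rho_0\otimes\rho_0$-average of $a\cdot b$ over $V\times V'$
is therefore at least $2\tau_V|a|$, and in the same way at least
$2\tau_{V'}|a|$. So pairs of cells with $|a|\le\max\{\tau_V,\tau_{V'}\}$
contribute a non-positive amount to~\eqref{eq:ab}.

It follows that the integral in~\eqref{eq:ab} is at most
$2\iint_S|a|^{-s}\rho_0\rho_0$, where $V\ni y$, $V'\ni y'$ and
\[
S:=\bigl\{\max\{\tau_V,\tau_{V'}\}<|a|<\delta,\ \ a\cdot b<2|a|^2\bigr\}.
\]

\step3{The remaining pairs}
The part of $S$ where $|b|\le3|a|$ contributes at most
$C\int_{|b|<3\delta}|b|^{-s}\,db\le C\delta^{d-s}$. On the rest of $S$ we may
assume that $|\xi(y')|\le|\xi(y)|$, at the cost of a factor $2$, by symmetry
and periodicity. There we have $|b|\le|b|/3+2|\xi(y)|$, that is,
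$|b|\le3|\xi(y)|$.

Fix $y\in V$ and let $\psi(b):=\Psi(y+b)-\Psi(y)-\nabla\Psi(y)\cdot b$. This
function is convex and non-negative, with $\nabla\psi(b)=a$ and
$\psi(b)\le a\cdot b$. By Lemma~\ref{lem:convex}, the remaining points $y'$
with $\tau/2<|a|\le\tau$ form a set of measure at most
$C|\xi(y)|^{d-1}\tau$. Summing over dyadic $\tau$, we bound the integral
over $y'$ by
\[
C|\xi(y)|^{d-1}\sum_{\tau_V<\tau\le1}\tau^{1-s}
\le C|\xi(y)|^{d-1}\begin{cases}\log N&\text{if }s=1,\\
(N\ell_V^{d-1})^{s-1}&\text{if }s>1.\end{cases}
\]
Here we used $\tau_V\ge c/N$ when $s=1$. Since $d-1\le s(d-1)\le2$, two
applications of Jensen's inequality bound the integral over $y$ by
\[
\frac CN\sum_i\Theta_N(\ell_{V_i})\le C\,\Theta_N(\sqrt D).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} under condition (b)]
Fix $\delta$ and let $\kappa:=2C_1\delta^{d-s}$. By (b), for large $N$ the
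right-hand side of~\eqref{ineq:D} is at most $\kappa$ whenever $D\le3D(0)$.
Put $t_*:=D(0)/\kappa$, which is positive and tends to zero. By continuity,
$D\le2D(0)$ on $[0,t_*]$, and
\[
\int_0^{t_*}I_\delta(\mu_N(t))\,dt\le D(0)+\kappa t_*=2\kappa t_* .
\]
Hence $I_\delta(\mu_N(t_N))\le4C_1\delta^{d-s}$ for some $t_N\le t_*$. As
$\delta$ is arbitrary, the sequence becomes prepared, and
Proposition~\ref{prop:mod} applies.
\end{proof}

\section{Preparation by a local estimate}\label{sec:local}

When $s(d-1)>2$, the distance $W_2$ no longer controls the moment of $\xi$
that appeared in Step~3. We use instead an estimate that is uniform over
small balls. In this section $\mu=\mu_N$, and constants may also depend on
$\Lambda$.

\begin{Theorem}\label{th:local}
Let $0<R\le1/40$, and suppose that $\mu(0)(B(z,R))\le\Lambda R^d$ for all
$z$. Then there is a time $t_0\le CR$ such that
\begin{equation}\label{eq:local1}
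I_\delta(\mu(t_0))\le C\Bigl(\Theta_N(R)+R\log\frac1R+\delta^{d-s}\Bigr)
\qquad\text{for all }\delta\in[R,1/4],
\end{equation}
and
\begin{equation}\label{eq:local2}
\Bigl|\int\phi\,d(\mu(t)-\mu(0))\Bigr|\le CR\,\|\phi\|_{C^2}
\qquad\text{for all }t\le t_0\text{ and }\phi\in C^2(\T^d).
\end{equation}
\end{Theorem}

Fix a smooth function $\chi$ with
$\mathbf 1_{B(0,2)}\le\chi\le\mathbf 1_{B(0,3)}$, and set
$\chi_z:=\chi((\cdot-z)/R)$. We follow the local mass and the local energy,
\begin{gather*}
M(t):=R^{-d}\sup_z\int\chi_z\,d\mu(t),\\
E(t,z):=R^{-d}\iint_{x\in B(z,R),\ 0<|x-y|<R}|x-y|^{-s}\,d\mu\,d\mu,
\qquad
\mathcal A(t):=\sup_z\int_0^tE(t',z)\,dt' .
\end{gather*}
The function $M$ is continuous, and $\mathcal A$ is finite because the
particles do not collide. Choose a constant $\bar M$, depending on $\Lambda$,
with $M(0)\le\bar M-2$. Let $t_1\in(0,\infty]$ be the first time at which
$M=\bar M$. For $t<t_1$ a covering argument gives
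\begin{equation}\label{growth}
\mu(t)(B(z,r))\le Cr^d\qquad\text{for all }z\text{ and all }r\ge R .
\end{equation}
We abbreviate $\omega:=R\log(1/R)+R^{d-s}$. The proof of
Theorem~\ref{th:local} rests on three lemmas, each valid for $t<t_1$.

\begin{Lemma}[Mass]\label{lem:mass}
$M(t)\le M(0)+CR^{-2}\bigl(\mathcal A(t)+t\omega\bigr)$.
\end{Lemma}

\begin{Lemma}[Triples]\label{lem:triple}
Let $\mathcal W(t,z)$ be the integral of $\diam\{x,y,w\}^{-s-1}$ with respect
to $\mu(t)^{\otimes3}$, taken over all triples in $B(z,2R)^3$ with
$0<\diam\{x,y,w\}<R$. Then
\[
\int_0^t\mathcal W(t',z)\,dt'\le CR^{2d-1}\bigl(R^2+\mathcal A(t)+t\omega\bigr).
\]
\end{Lemma}

\begin{Lemma}[Pairs]\label{lem:pair}
For every $A\ge1$ there is a constant $C_A$ such that
\[
E(t,z)\le\frac{C}{A}\,R^{1-2d}\,\mathcal W(t,z)+C_A\bigl(\Theta_N(R)+\omega\bigr),
\]
with $C$ independent of $A$.
\end{Lemma}

\subsection{Proof of Lemma~\ref{lem:mass}}

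By \eqref{eq:K}, \eqref{growth} and a dyadic decomposition,
\[
\int_{|x-y|\ge R}|K(x-y)|\,d\mu(y)\le C\omega/R .
\]
The term $O(|x|)$ in~\eqref{eq:K} obeys the same bound. So if $\phi\in C^2$
is supported in $\overline{B(z,3R)}$, then
\begin{equation}\label{weakloc}
\biggl|\frac d{dt}\int\phi\,d\mu-\frac12\iint_{0<|x-y|<R}
\frac{(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)}{|x-y|^{s+2}}\,d\mu\,d\mu\biggr|
\le C\|\nabla\phi\|_\infty R^{d-1}\omega .
\end{equation}
Only pairs in $B(z,4R)$ contribute to the double integral. Covering this ball
by a bounded number of balls of radius $R$, we find
\begin{equation}\label{cover}
\int_0^t\iint_{x\in B(z,4R),\ 0<|x-y|<R}|x-y|^{-s}\,d\mu\,d\mu\,dt'
\le CR^d\mathcal A(t).
\end{equation}
The lemma follows by taking $\phi=\chi_z$, for which
$|\nabla\phi|\le C/R$ and $|D^2\phi|\le C/R^2$.\qed

\subsection{Proof of Lemma~\ref{lem:triple}}

Identify $B(z,4R)$ with a Euclidean ball. For $0<\e\le R$ define
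\[
u(t,x):=\int\chi_z(w)\sqrt{\e^2+|x-w|^2}\,d\mu(t;w),\qquad
\mathcal M(t):=\int\chi_z\,u(t,\cdot)\,d\mu(t).
\]
The function $u$ is convex in $x$. On $B(z,4R)$ it satisfies
$0\le u\le CR^{d+1}$ and $|\nabla u|\le CR^d$. In particular,
$0\le\mathcal M\le CR^{2d+1}$.

As $\mathcal M$ is a symmetric quadratic form in $\mu$, its derivative is
twice the derivative in~\eqref{weakloc} for the frozen test function
$\phi=\chi_zu(t,\cdot)$. This function satisfies
\[
|\nabla\phi|\le CR^d,\qquad
D^2\phi\ge\chi_zD^2u-CR^{d-1}\mathrm{Id}\ge-CR^{d-1}\mathrm{Id},
\]
and it equals $u$ on $B(z,2R)$. We keep the pairs in $B(z,2R)$, and estimate
all others by the lower bound on $D^2\phi$ and~\eqref{cover}. This gives
\begin{equation}\label{mor}
\int_0^t\iint_{\substack{x,y\in B(z,2R)\\0<|x-y|<R}}
\frac{(\nabla u(x)-\nabla u(y))\cdot(x-y)}{|x-y|^{s+2}}\,d\mu\,d\mu\,dt'
\le CR^{2d-1}\bigl(R^2+\mathcal A(t)+t\omega\bigr).
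\end{equation}

Write $\nu(x)=x/|x|$ and $\nu(0)=0$. As $\e\to0$, the numerator
in~\eqref{mor} converges to the integral against $\chi_z(w)\,d\mu(w)$ of
\[
\bigl(\nu(x-w)-\nu(y-w)\bigr)\cdot(x-y).
\]
For $w\in\{x,y\}$ this expression equals $|x-y|$. Otherwise it equals
$(|x-w|+|y-w|)(1-\cos\vartheta)$, where $\vartheta$ is the angle of the
triangle $xyw$ at $w$. It is thus non-negative. It is at least $|x-y|/2$
whenever $|x-y|=\diam\{x,y,w\}$, since then $\vartheta\ge\pi/3$. Every triple
can be ordered so that its first two points realize the diameter, and
$\mu^{\otimes3}$ is symmetric. The lemma now follows from Fatou's lemma.\qed

\subsection{Proof of Lemma~\ref{lem:pair}}

Let $r$ run through $\{2^{-k}R:k\ge1\}$. For a particle $x\in B(z,R)$ put
$q_r(x):=\mu(B(x,r)\setminus\{x\})$. Pairs at distance at least $R/2$ are
controlled by~\eqref{growth}, so
\begin{equation}\label{eq:E}
R^dE(t,z)\le C\int_{B(z,R)}\sum_r r^{-s}q_r\,d\mu+CR^{2d-s}.
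\end{equation}
The pairs $(y,w)\in B(x,r)^2$ with $y\ne x$ have mass $q_r(q_r+1/N)$.
Together with $x$ they form triples in $B(z,2R)$ whose diameter lies in
$(0,2r)$. Summing a geometric series for each triple, we get
\begin{equation}\label{eq:W}
\int_{B(z,R)}\sum_r r^{-s-1}q_r\Bigl(q_r+\frac1N\Bigr)\,d\mu\le C\,\mathcal W(t,z).
\end{equation}

Let $\lambda:=AR^{d-1}$. Either $q_r+1/N\ge\lambda r$, or both
$q_r<\lambda r$ and $r>1/(N\lambda)$. Hence
\[
r^{-s}q_r\le\frac1\lambda\,r^{-s-1}q_r\Bigl(q_r+\frac1N\Bigr)
+\lambda r^{1-s}\,\mathbf 1_{r>1/(N\lambda)} .
\]
The sum of the last term over $r$ is at most $C\lambda(N\lambda)^{s-1}$ if
$s>1$, and at most $C\lambda\log(2+N\lambda R)$ if $s=1$. In both cases it is
at most $C_A\Theta_N(R)$. Inserting this and~\eqref{eq:W} into~\eqref{eq:E},
and using $\mu(B(z,R))\le CR^d$, proves the lemma.\qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{th:local}]
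Put $\Xi:=\Theta_N(R)+\omega$. For $t<t_1$, Lemmas~\ref{lem:triple}
and~\ref{lem:pair} give
\[
\mathcal A(t)\le\frac CA\bigl(R^2+\mathcal A(t)\bigr)+C_At\,\Xi .
\]
For large $A$ we absorb $\mathcal A(t)$ into the left-hand side. With
Lemma~\ref{lem:mass} this yields
\[
\mathcal A(t)\le\frac CA R^2+C_At\,\Xi,\qquad
M(t)\le M(0)+\frac CA+C_A\frac{t\,\Xi}{R^2}.
\]
Fix $A$ so large that $C/A\le1/2$, and put $t_*:=R^2/(2C_A\Xi)$. Then
$M(t)\le\bar M-1$ for $t<\min\{t_1,t_*\}$. By continuity, $t_1>t_*$.

We have $t_*\le CR$ and $\mathcal A(t_*)\le CR^2$. Covering $\T^d$ by
$CR^{-d}$ balls of radius $R$ gives
\[
\int_0^{t_*}I_R(\mu(t))\,dt\le CR^2 .
\]
Therefore $I_R(\mu(t_0))\le C\,\Xi$ for some $t_0\le t_*$. By~\eqref{growth},
$I_\delta\le I_R+C\delta^{d-s}$ on $[0,t_*]$ for $\delta\ge R$, which
proves~\eqref{eq:local1}. Finally, by \eqref{weak} and~\eqref{growth}, the
left-hand side of~\eqref{eq:local2} is at most
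\[
C\|\phi\|_{C^2}\int_0^{t_*}\bigl(I_R(\mu(t))+1\bigr)\,dt\le CR\,\|\phi\|_{C^2}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} under condition (a)]
Apply Theorem~\ref{th:local} with $R=R_N$. Since $R_N\to0$ and
$\Theta_N(R_N)\to0$, the sequence becomes prepared, and
Proposition~\ref{prop:mod} applies. If
$R_N:=W_\infty(\mu_N(0),\rho_0)=o(r_N)$, then the $\mu_N(0)$-mass of
$B(z,R_N)$ is at most the $\rho_0$-mass of $B(z,2R_N)$. Thus (a) holds in
this case.
\end{proof}

\section{Sharpness}\label{sec:sharp}

This section proves Theorem~\ref{th:sharp}. We place the particles on
parallel lines, along which they exert a pressure that \eqref{pde} does not
contain. Coordinates on $\T^d$ are written $x=(x^1,x')$.

\subsection{The configuration}

Let $h\ge2$ be a large number, to be fixed in terms of $d$ and $s$ only.
Constants without a subscript $h$ do not depend on it. Put
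\[
\ell:=h^{-s-1}/16,\qquad J:=[-\ell/2,\ell/2].
\]
Let $\rho_0=\rho_0(x^1)$ be a smooth positive probability density with
$\rho_0\le2h$ everywhere, $\rho_0=2h$ on $J$, and $\rho_0\le2$ outside $2J$.
Choose points $z_1,\dots,z_n$ that cut the circle into arcs of $\rho_0$-mass
$1/n$. The initial positions are
\[
(z_i,k/m),\qquad 1\le i\le n,\quad k\in(\Z/m\Z)^{d-1}.
\]
Since $g$ is even in each coordinate, the forces on such a configuration are
parallel to the $x^1$-axis, and they are the same on all lines. The solution
therefore keeps this product form.

Define
\[
\Gamma:=m^{1-d}n^{s-1}\sum_{k=1}^nk^{-s}.
\]
If $s>1$, then $\Gamma\asymp\Theta_N(1/m)$. If $s=1$, then
$\Gamma=\Theta_N(1/m)+o(1)$. By hypothesis, $\Gamma\ge\gamma$ for some
$\gamma>0$ and all large $N$. Since $s<d$, this implies $n/m\to\infty$. It
follows that $W_\infty(\mu_N(0),\rho_0)\le C_h/m$.

\subsection{Proof of Theorem~\ref{th:sharp}}

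Suppose that, along a subsequence, $\mu_N(t)\rightharpoonup\rho(t)$ for all
$t\in[0,T]$, where $\rho$ is a continuous weak solution. After decreasing $T$
we may assume that
\[
\|\rho(t)-\rho_0\|_\infty\le\min\{\gamma,h\}\qquad\text{on }[0,T].
\]
Fix $\delta\le\ell/4$ so small that each error term $C_h\delta^{d-s}$ below
is at most $\gamma$. Let $\eta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$.

\step1{Initial energy}
Consider first pairs on the same line. If $z_i\notin3J$, the gaps within
distance $2\delta$ of $z_i$ are at least $1/(2n)$. All other gaps are at least
$1/(2hn)$, and at most a fraction $6h\ell+1/n$ of the $z_i$ lies in $3J$.
For large $N$ these pairs contribute at most
$C(1+h^{s+1}\ell)\Gamma\le C\Gamma$ to $I_{2\delta}(\mu_N(0))$.

Particles on different lines are at least $1/m$ apart, and a ball of radius
$r\ge1/m$ has mass at most $C_hr^d$. Such pairs contribute at most
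$C_h\delta^{d-s}$. Altogether, $I_{2\delta}(\mu_N(0))\le C\Gamma$.

\step2{Energy at later times}
The function $G:=g-\eta(|x|/\delta)|x|^{-s}/s$ is continuous, and
$\|G\|_{L^1}\le C$. Since $H$ does not increase,
\[
I_\delta(\mu_N(t))\le I_{2\delta}(\mu_N(0))
+s\iint G(x-y)\,d\bigl(\mu_N(0)^{\otimes2}-\mu_N(t)^{\otimes2}\bigr).
\]
The last term is bounded uniformly in $N$ and $t$, and its limit is at most
$C\|\rho(t)-\rho_0\|_\infty\le C\gamma$. By dominated convergence,
\begin{equation}\label{upper}
\limsup_N\frac1{T\Gamma}\int_0^TI_\delta(\mu_N(t))\,dt\le C_2 .
\end{equation}

\step3{Energy in the dense region}
Let $Q_N(t)$ be the part of $I_\delta(\mu_N(t))$ that comes from pairs on a
common line, with both first coordinates in $J$ and at distance at most
$\delta/2$. Fix $t$. Since $\rho(t)\ge h$ on $J\times\T^{d-1}$, for large $N$
each line carries $q\ge h\ell n/2$ particles in $J$. Call their first
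coordinates $\zeta_1<\dots<\zeta_q$.

For $k\le\delta q/(8\ell)$ there are at least $q/2$ differences
$\zeta_{i+k}-\zeta_i$, and their sum is at most $k\ell$. So at least $q/4$ of
them are at most $4k\ell/q$, which is at most $\delta/2$. Therefore
\[
Q_N(t)\ge\frac{m^{d-1}}{N^2}\sum_{k\le\delta q/(8\ell)}
\frac q4\Bigl(\frac q{4k\ell}\Bigr)^s
\ge c\,\ell h^{s+1}\,m^{1-d}n^{s-1}\sum_{k\le\delta hn/16}k^{-s}.
\]
The last sum is asymptotic to $\sum_{k\le n}k^{-s}$. By Fatou's lemma,
\begin{equation}\label{lower}
\liminf_N\frac1{T\Gamma}\int_0^TQ_N(t)\,dt\ge c_3\,\ell h^{s+1}.
\end{equation}

\step4{Contradiction}
Choose a smooth periodic $\phi=\phi(x^1)$ with $\phi''\ge-1$ everywhere and
$\phi''\ge1/(2\ell)-1$ on $J$. Let
$K_\delta(x):=\eta(2|x|/\delta)\,x|x|^{-s-2}$. The kernel $K-K_\delta$ is
continuous, and both $\mu_N$ and $\rho$ satisfy~\eqref{weak}. Hence
\[
\int_0^T\!\!\iint_{x\ne y}\bigl(\nabla\phi(x)-\nabla\phi(y)\bigr)\cdot
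K_\delta(x-y)\,d\mu_N\,d\mu_N\,dt
\]
converges to the same expression for $\rho$, which is at most
$C_hT\delta^{d-s}\le T\gamma$. With $a=x-y$, the integrand equals
\[
\eta(2|a|/\delta)\,\frac{(a^1)^2}{|a|^{s+2}}
\int_0^1\phi''(y^1+\vartheta a^1)\,d\vartheta .
\]
Its integral over $x$ and $y$ is therefore at least
$Q_N/(2\ell)-I_\delta(\mu_N)$. Dividing by $T\Gamma$ and using \eqref{upper}
and~\eqref{lower}, we find
\[
\tfrac12c_3h^{s+1}\le C_2+1 .
\]
The constants $c_3$ and $C_2$ depend only on $d$ and $s$, so this is false
for large $h$.\qed

\appendix

\section{A heuristic explanation of the threshold}\label{app:heur}

This appendix is not used in the proofs. Cut the torus into parallel tubes of
width $R$, and move each particle to the axis of its tube. No particle
travels farther than $CR$, and each axis now carries $n\approx NR^{d-1}$
particles. The interactions along an axis have energy of order
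\[
\frac1N\sum_{k=1}^n\Bigl(\frac nk\Bigr)^s\approx\Theta_N(R)
\]
per particle. This energy acts as an additional pressure along the axes. It
competes with the mean field exactly when $\Theta_N(R)$ is of order one, that
is, when $R$ is of order $r_N$. Theorem~\ref{th:local} says that, up to terms
that vanish with $R$, no other arrangement inside balls of radius $R$ can
retain more energy than this.

\section{Proof of Proposition~\ref{prop:mod}}\label{app:mod}

Here constants may depend on $\rho$ and $T$. Write $\mu=\mu_N$,
$\sigma=\mu-\rho$ and $v=K*\rho$, and let
\[
F:=\iint_{x\ne y}g(x-y)\,d\sigma\,d\sigma
=H(\mu)-2\int g*\rho\,d\mu+H(\rho).
\]
Differentiating the three terms gives the identity of~\cite{Duerinckx,Serfaty},
\begin{equation}\label{dF}
\dot F=-\frac2N\sum_i|\dot x_i-v(x_i)|^2
+\iint_{x\ne y}(v(x)-v(y))\cdot\nabla g(x-y)\,d\sigma\,d\sigma .
\end{equation}

\step1{Splitting the kernel}
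For $0<\e\le1/2$ let $\beta_\e(\tau):=\min\{1,\tau/\e^2\}^d$, and put
\[
g^\e:=c_{d,s}\int_0^\infty\tau^{\alpha-1}\beta_\e\,(p_\tau-1)\,d\tau,\qquad
g_\e:=c_{d,s}\int_0^\infty\tau^{\alpha-1}(1-\beta_\e)\,p_\tau\,d\tau .
\]
Then $g-g^\e-g_\e$ is a constant, $0\le g_\e\le C|x|^{-s}$, and
$\int g_\e\le C\e^{d-s}$. As $\e\to0$, $g_\e$ tends to zero uniformly away
from the origin. The bound $|x||\nabla p_\tau|\le Cp_{2\tau}$ gives
$|x||\nabla g_\e|\le Cg_{2\e}$.

For $k\ne0$ the Fourier coefficient of $g^\e$ is $f_\e(|k|)$, where
\[
f_\e(r)=c_{d,s}\int_0^\infty\tau^{\alpha-1}\beta_\e(\tau)e^{-4\pi^2r^2\tau}\,d\tau>0 .
\]
The function $f_\e$ is decreasing. With $P:=2\alpha+2d$, the substitution
$\tau\mapsto\tau/r^2$ shows that $r^Pf_\e(r)$ is non-decreasing and bounded.
In particular, $g^\e\in C^2$. Also $f_\e(|k|)\to\hat g(k)>0$ as $\e\to0$.

Define the non-negative quantities
\[
X_\e:=\sum_{k\ne0}f_\e(|k|)\,|\hat\sigma(k)|^2,\qquad
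Y_\e:=\iint_{x\ne y}g_\e(x-y)\,d\mu\,d\mu .
\]
Since $\rho$ is bounded,
\begin{equation}\label{FXY}
|F-X_\e-Y_\e|\le C\e^{d-s}+C_\e/N .
\end{equation}

\step2{The commutator}
The part of the double integral in~\eqref{dF} that involves $g_\e$ is at most
\[
C\iint_{x\ne y}g_{2\e}\,d(\mu+\rho)\,d(\mu+\rho)\le C(Y_{2\e}+\e^{d-s}).
\]
The part that involves $g^\e$ equals
\[
2\pi i\sum_{k,l\ne0}\bigl(kf_\e(|k|)-lf_\e(|l|)\bigr)\cdot\hat v(l-k)\,
\hat\sigma(k)\overline{\hat\sigma(l)} .
\]
The two monotonicity properties of $f_\e$ give, uniformly in $\e$,
\[
\bigl|kf_\e(|k|)-lf_\e(|l|)\bigr|\le C|k-l|^{1+P/2}\sqrt{f_\e(|k|)f_\e(|l|)} .
\]
If $|k-l|\le|k|/2$, this follows from the mean value theorem, because
$r|f_\e'(r)|\le Pf_\e(r)$. Otherwise $1\le|k|,|l|\le3|k-l|$, and the ratio of
the two values of $f_\e$ is at most $(3|k-l|)^P$. As $v$ is smooth, Young's
inequality bounds the sum by $CX_\e$. Using~\eqref{FXY} for $\e$ and $2\e$,
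we conclude that
\begin{equation}\label{gron}
\dot F\le CF+C\e^{d-s}+C_\e/N .
\end{equation}

\step3{Passing to the limit}
Given $\theta>0$, take $\delta$ and $t_N$ from the definition of becoming
prepared. At time $t_N$ we have $\sigma\rightharpoonup0$, so $X_\e\to0$ as
$N\to\infty$. At that time also
\[
Y_\e\le CI_\delta(\mu)+\sup_{|x|\ge\delta}g_\e .
\]
By \eqref{FXY}, \eqref{gron} and Gronwall's lemma,
\[
\limsup_{N\to\infty}\ \sup_{t_N\le t\le T}\bigl(X_\e+|F|\bigr)
\le C\Bigl(\theta+\e^{d-s}+\sup_{|x|\ge\delta}g_\e\Bigr).
\]
On $[0,t_N]$ the measure $\mu_N(t)$ is uniformly close to $\rho_0$ by
assumption. Letting first $\e\to0$ and then $\theta\to0$, we find that
$\sup_{0\le t\le T}|\hat\sigma(t,k)|\to0$ for every $k$, and that $F(t)\to0$
for every $t>0$. Since $\T^d$ is compact, the first statement gives uniform
convergence in $W_2$. The second then gives $H(\mu_N(t))\to H(\rho(t))$.\qed

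\begin{thebibliography}{99}

\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e.
\emph{Gradient Flows in Metric Spaces and in the Space of Probability
Measures}. Birkh\"auser, 2005.

\bibitem{BO} R.~J. Berman and M.~\"Onnheim. Propagation of chaos for a class
of first order models with singular mean field interactions.
\emph{SIAM J. Math. Anal.} 51 (2019).

\bibitem{BJW} D.~Bresch, P.-E. Jabin and Z.~Wang. Modulated free energy and
mean field limit. arXiv:1912.03152.

\bibitem{CCH} J.~A. Carrillo, Y.-P. Choi and M.~Hauray. The derivation of
swarming models: mean-field limit and Wasserstein distances. In
\emph{Collective Dynamics from Bacteria to Crowds}, Springer, 2014.

\bibitem{CRS} A.~Chodron de Courcel, M.~Rosenzweig and S.~Serfaty. Sharp
uniform-in-time mean-field convergence for singular periodic Riesz flows.
arXiv:2304.05315.

\bibitem{CJ} Y.-P. Choi and I.-J. Jeong. Classical solutions for fractional
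porous medium flow. \emph{Nonlinear Anal.} 210 (2021).

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao.
Global existence and scattering for rough solutions of a nonlinear
Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{Cordero} D.~Cordero-Erausquin. Sur le transport de mesures
p\'eriodiques. \emph{C. R. Acad. Sci. Paris S\'er. I} 329 (1999).

\bibitem{Dobrushin} R.~L. Dobrushin. Vlasov equations.
\emph{Funct. Anal. Appl.} 13 (1979).

\bibitem{Duerinckx} M.~Duerinckx. Mean-field limits for some Riesz
interaction gradient flows. \emph{SIAM J. Math. Anal.} 48 (2016).

\bibitem{Hauray} M.~Hauray. Wasserstein distances for vortices approximation
of Euler-type equations. \emph{Math. Models Methods Appl. Sci.} 19 (2009).

\bibitem{HRS} E.~Hess-Childs, M.~Rosenzweig and S.~Serfaty. A sharp
commutator estimate for all Riesz modulated energies. arXiv:2511.13461.

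\bibitem{JW} N.~Jiang and J.~Wu. Quantitative propagation of chaos for the
repulsive Vlasov--Riesz--Fokker--Planck equation with rough initial data.
arXiv:2610.40422.

\bibitem{MPV} J.~Mateu, L.~Prat and J.~Verdera. The capacity associated to
signed Riesz kernels, and Wolff potentials. \emph{J. Reine Angew. Math.} 578
(2005).

\bibitem{Moini} N.~Moini. Kinetic interaction Morawetz and concentration
estimates. arXiv:2109.05004.

\bibitem{NRS} Q.~H. Nguyen, M.~Rosenzweig and S.~Serfaty. Mean-field limits
of Riesz-type singular flows. arXiv:2107.02592.

\bibitem{NS} Q.~H. Nguyen and S.~Serfaty. Singular mean-field limits via a
multiscale mollification metric. arXiv:2607.10686.

\bibitem{PP} J.~W. Portegies and M.~A. Peletier. Well-posedness of a
parabolic moving-boundary problem in the setting of Wasserstein gradient
flows. \emph{Interfaces Free Bound.} 12 (2010).

\bibitem{Rosenzweig} M.~Rosenzweig. Commutators, mean-field, and
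supercritical mean-field limits for Coulomb/Riesz gases. arXiv:2603.02169.

\bibitem{Serfaty} S.~Serfaty, with an appendix by M.~Duerinckx and
S.~Serfaty. Mean field limit for Coulomb-type flows. \emph{Duke Math. J.} 169
(2020).

\end{thebibliography}

\end{document}
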